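\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[subsection]{Remark}
\newtheorem{comm}[subsection]{Comments}
\renewcommand{\theequation}{\alph{equation}}

\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\hr}[1]{\mathscr H(#1)}
\newcommand{\dd}{\mathrm d}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\DD}{\mathbf D}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\OO}{\mathscr O}

\title{Automatic algebraicity of isomorphisms in non-archimedean geometry}
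\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be affine varieties over a complete non-archimedean field of
characteristic zero, with $Y$ of non-negative logarithmic Kodaira dimension.
We prove that every isomorphism $X\an\to Y\an$ is algebraic. So is every finite
surjective morphism, provided the residue characteristic is zero or exceeds its
degree. Thus $Y$ is determined among affine varieties by its analytification and,
in contrast with the complex case, has no transcendental automorphisms. The
hypothesis on the Kodaira dimension cannot be dropped: over $\C_p$ we construct
non-isomorphic smooth affine varieties whose analytifications are isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

We show that an affine variety of non-negative Kodaira dimension can be recovered
from its Berkovich analytification, and that an arbitrary affine variety cannot.
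Throughout, $k$ is a complete non-archimedean field of characteristic zero, a
\emph{variety} is a geometrically integral quasi-projective $k$-scheme, and
$\kappa$ is the logarithmic Kodaira dimension.

\begin{theo}\label{main}
Let $X$ and $Y$ be affine varieties with $\kappa(Y)\geq0$. A morphism
$f\colon X\an\to Y\an$ is algebraic in each of the following cases:
\begin{enumerate}
\item $f$ is an isomorphism;
\item more generally, $f$ is finite and surjective, of degree $d$ with $\abs{d!}=1$.
\end{enumerate}
\end{theo}

\begin{comm}
A \emph{log model} of a variety $Y$ is a smooth projective variety $\overline Y$
with a simple normal crossing divisor $D$ and a projective birational morphism
$\overline Y\setminus D\to Y$. A \emph{logarithmic $m$-form} on $Y$ is a global
section of $m(K_{\overline Y}+D)$; this notion does not depend on the log model.
The hypothesis $\kappa(Y)\geq0$ says that there is a non-zero logarithmic $m$-form
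for some $m\geq1$. Nothing is assumed about the singularities or the reduction
of $X$ and $Y$. The condition $\abs{d!}=1$ is empty in residue characteristic zero,
and means $d<p$ in residue characteristic $p$.
\end{comm}

\begin{coro}\label{cor}
Let $Y$ be an affine variety with $\kappa(Y)\geq0$. Every affine variety $X$ with
$X\an\simeq Y\an$ is isomorphic to $Y$, and
$\operatorname{Aut}(Y\an)=\operatorname{Aut}(Y)$.
\end{coro}

\begin{comm}\label{earlier}
Our starting point is the theorem of Ducros that invertible analytic functions on a
variety are algebraic \cite[Corollary 1.3]{ducros}. It implies that every analytic map
from a variety to a subvariety of a torus is algebraic. Other algebraicity theorems
are known for hyperbolic targets: curves \cite{cherry}, varieties with enough
symmetric or jet differentials \cite{cherry-ru,hsx}, Shimura varieties and period
images \cite{osz,bosy}.

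Theorem \ref{main} needs neither units nor hyperbolicity. It applies to the complement
of any smooth hypersurface of degree at least $n+1$ in $\PP^n$, and to all smooth affine
log Calabi--Yau varieties. A typical example is the cubic surface
\[x^2+y^2+z^2=xyz+c\qquad(c\neq0,4),\]
which has Kodaira dimension zero and only constant units.
\end{comm}

When $\kappa=-\infty$ there may be transcendental automorphisms, such as
$(x,y)\mapsto(x,y+g(x))$ with $g$ entire. In fact the analytification may then forget
the isomorphism class itself.

\begin{theo}\label{exotic}
Assume that $k$ is algebraically closed, of residue characteristic $p>0$. There exist
a smooth affine surface $S$ and a vector bundle $\mathscr E$ on $S$, of some rank $r$,
such that $\mathscr E\an$ is trivial and the total space $X$ of $\mathscr E$ is not
isomorphic to $S\times\A^r$. Thus $X$ and $S\times\A^r$ are non-isomorphic smooth affine
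varieties with isomorphic analytifications.
\end{theo}

\begin{comm}
By Ducros's theorem, an analytically trivial line bundle on a variety is trivial.
Theorem \ref{exotic} shows that this fails in higher rank. The obstruction is a
zero-cycle on the square of an elliptic curve. Over $\C$, zero-cycles on such a surface
which vanish analytically but not algebraically were studied by Esnault and Levine
\cite{esnault-levine}.
\end{comm}

\begin{rema}
Over $\C$, biholomorphisms between varieties of log general type are algebraic
\cite{ko,sakai}, but Theorem \ref{main} is false in Kodaira dimension zero. One
counterexample is the automorphism $(x,y)\mapsto(xe^{xy},ye^{-xy})$ of $(\C^\times)^2$.
Another is the flow of $(2z-xy)\partial_y-(2y-xz)\partial_z$ on the cubic surface
of \ref{earlier}.
\end{rema}

\begin{rema}
Affineness is needed too. Let $\pi\colon\Gm\an\to E\an$ be the uniformization of a Tate
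curve with parameter $q$. The automorphism $(e,z)\mapsto(e-\pi(z),z)$ of
$(E\times\Gm)\an$ induces an analytic isomorphism between
$(E\times\Gm)/\langle(\pi(-1),-1)\rangle$ and $E\times\Gm$. Both surfaces have
$\kappa=0$. They are not isomorphic, since their Albanese varieties are the Tate curves
with parameters $q^2$ and $q$.

The logarithmic plurigenera, on the other hand, are analytic invariants of all varieties
(Proposition \ref{pullback}). Over $\C$ even this fails, by Serre's example
\cite[VI.3]{hartshorne}.
\end{rema}

\begin{rema}
We do not know whether the condition $\abs{d!}=1$ can be removed, nor whether
Theorem \ref{main} holds for all generically smooth morphisms. Our proof uses properness
in an essential way.
\end{rema}

\subsection*{Strategy of the proof}
After a field extension we may assume that $k$ is algebraically closed with
$\abs{k^\times}=\R_+^\times$, and we do so in the next two statements. Call a component
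of the boundary of a log model \emph{polar} if, for some $m\geq1$, some logarithmic
$m$-form has a pole of order exactly $m$ along it. Theorem \ref{main} combines an analytic
result with a birational one.

\begin{theo}[Meromorphy along polar components]\label{polar}
Let $X$ and $Y$ be normal affine varieties and let $f\colon X\an\to Y\an$ be finite and
surjective, of degree $d$ with $\abs{d!}=1$. For every $h\in\OO(X)$, the norm
$\mathrm N_f(h)\in\OO(Y\an)$ is meromorphic along every polar component of every log
model of $Y$.
\end{theo}

\begin{prop}[Polar components suffice]\label{suffice}
Every affine variety $Y$ with $\kappa(Y)\geq0$ has a log model with the following property:
an analytic function on $Y\an$ which is meromorphic along the polar components is algebraic.
\end{prop}

\subsection{Overview of the proof of Theorem \ref{polar}}
Suppose that $f$ is an isomorphism, and let $g_j$ be generators of $\OO(Y)$. Near infinity,
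$X\an$ is locally a family of punctured polydiscs. Along the Gauss points of these polydiscs,
$\log\max\abs{f^*g_j}$ is a convex function of the logarithms of the radii, and it tends to
infinity. It therefore grows at least linearly. This \emph{lower} bound for $f$ is a polynomial
\emph{upper} bound for $f^{-1}$, valid at the images of the Gauss points of $X$.

To prove that $f^{-1}$ is meromorphic we need such a bound at the Gauss points of $Y$. For
an automorphism of the affine plane, the two families of points are unrelated. A logarithmic
form ties them together: its pointwise norm is an analytic invariant, and near a polar component
this norm is almost maximal only close to Gauss points. We compare the maximal values over all
boundary components along which meromorphy fails, and reach a contradiction at the largest one.

\subsection{About the proof of Proposition \ref{suffice}}
As $Y$ is affine, it has a good minimal model by \cite{bchm}. The components which are not polar
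are contracted there, and meromorphic functions extend across subsets of codimension two.

\subsection{Structure of the paper}
Section \ref{reminders} sets up the norm of a pluricanonical form, the local description of the
boundary, and two inequalities of classical type. Section \ref{proofs} contains the proofs. That
of Theorem \ref{exotic} comes last and is independent of the others.

\section{Reminders on analytic geometry}\label{reminders}

\subsection{General references}\label{general}
For Berkovich spaces, their dimension theory and quasi-smoothness, see
\cite{berkovich1990,berkovich1993,families}. We use the following extension theorems of
Bartenwerfer, in the form given in \cite[Proposition 2.10]{ducros}. Let $T$ be a nowhere dense
Zariski-closed subset of a reduced analytic space $Z$.
\begin{enumerate}
\item If $Z$ is normal, an analytic function on $Z\setminus T$ extends analytically to $Z$ when
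it is bounded, and also when $T$ has codimension at least $2$.
\item If $T$ has codimension at least $2$, a meromorphic function on $Z\setminus T$ extends
meromorphically to $Z$.
\end{enumerate}
We also use two GAGA statements \cite[Proposition 2.9 and Lemma 2.8]{ducros} about a variety $Z$.
\begin{enumerate}\setcounter{enumi}{2}
\item If $Z$ is projective, every meromorphic function on $Z\an$ is rational.
\item A rational function on $Z$ which is analytic on $Z\an$ is regular.
\end{enumerate}

\begin{lemm}\label{descent}
Let $X$ be an affine variety, let $g\in\OO(X\an)$ and let $K$ be a complete extension of $k$.
If $g_K$ is algebraic, so is $g$.
\end{lemm}

\begin{proof}
Write $g_K=\sum\lambda_ig_i$ with $\lambda_i\in K$ and with $g_i\in\OO(X)$ linearly independent
over $k$. The $g_i$ remain independent on some finite closed subscheme of $X$. Restricting to it
shows that $\lambda_i\in k$. Then $g-\sum\lambda_ig_i$ vanishes after base change, hence vanishes.
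\end{proof}

\emph{From here to the end of \ref{proof-suffice}, $k$ is algebraically closed and
$\abs{k^\times}=\R_+^\times$.} The letter $C$ stands for positive constants which may change from
line to line.

\subsection{Divisorial points}\label{divisorial}
Let $Z$ be a reduced analytic space of pure dimension $n$, either affinoid or the analytification
of a variety. A point $x\in Z$ is \emph{divisorial} if the residue field of $\hr x$ has transcendence
degree $n$ over $\widetilde k$. Every non-empty affinoid domain contains such a point, in its Shilov
boundary. A divisorial point lies in no nowhere dense Zariski-closed subset. Hence $Z$ is quasi-smooth
there, and birational varieties have the same divisorial points.

Let $x$ be divisorial and put $F=\hr x$. Choose analytic functions $t_1,\ldots,t_n$ near $x$, of absolute
value $1$ at $x$, whose residues form a transcendence basis of $\widetilde F$ over $\widetilde k$. They
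send $x$ to the Gauss point of $\A^n$, whose fiber has dimension zero. So $F$ is finite over the closure
$F_0$ of $k(t_1,\ldots,t_n)$. In particular $\widetilde F$ is finitely generated over $\widetilde k$, and
we can take the transcendence basis to be separating. We then call $t$ a \emph{system of coordinates} at $x$.
Since $F_0$ is stable \cite[\S\S3.6.2 and 5.3.2]{bgr}, the extension $F/F_0$ is then unramified.

There is a morphism of $k$-algebras $\tau\colon F\to F[\![s_1,\ldots,s_n]\!]$ such that
\begin{equation}\label{taylor}
\tau(t_i)=t_i+s_i,\qquad\tau(g)(0)=g,\qquad\tau(F^\circ)\subset F^\circ[\![s]\!].
\end{equation}
Indeed, Taylor expansion sends a polynomial in $t$ of Gauss norm $1$ to a unit of $F^\circ[\![s]\!]$. It
therefore extends to $F_0^\circ$ by localization and completion, and then to $F^\circ$, which is \'etale over
$F_0^\circ$. All coefficients of $\tau(g)$ have absolute value at most $\abs g$. The coefficient of $s_i$
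is a bounded derivation extending $\partial/\partial t_i$. Consequently the $\dd t_i$ form a basis of
$\Omega_Z\otimes\hr x$, and $\abs{\partial g/\partial t_i}\leq\abs g$ at $x$ for every $g$ analytic near $x$.

\subsection{The norm of a pluricanonical form}\label{norm}
An \emph{$m$-form} is a section of $(\Omega_Z^n)^{\otimes m}$. If
$\omega=a\,(\dd t_1\wedge\cdots\wedge\dd t_n)^m$ near $x$, we set $\norm\omega(x)=\abs{a(x)}$. By the above,
\begin{equation}\label{hadamard}
\norm{\dd g_1\wedge\cdots\wedge\dd g_n}(x)\leq\abs{g_1(x)}\cdots\abs{g_n(x)}.
\end{equation}
Applying this to two systems of coordinates shows that $\norm\omega(x)$ does not depend on $t$. This is
Temkin's K\"ahler seminorm \cite{temkin}, which goes back to Kontsevich--Soibelman \cite{ks} and
Musta\c{t}\u{a}--Nicaise \cite{mn}. We use it only at divisorial points. It has the following properties.
\begin{enumerate}
\item The norm of a logarithmic $m$-form on a variety is bounded. To see this, cover a log model by finitely
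many affinoid domains with \'etale coordinates adapted to the boundary, and apply \eqref{hadamard}.
\item Let $f$ be a morphism of $n$-dimensional spaces, and assume that $\hr x$ has finite degree $e$ over
$\hr{f(x)}$. Then $x$ is divisorial if and only if $f(x)$ is, and in this case
$\norm{f^*\omega}(x)\leq\norm\omega(f(x))$ by \eqref{hadamard}. Equality holds if $\abs{e!}=1$, because the
residue extension is then separable, so that coordinates at $f(x)$ pull back to coordinates at $x$.
\end{enumerate}

The next two lemmas are inequalities of Izumi and of \L ojasiewicz type.

\begin{lemm}\label{izumi}
Let $W$ be a connected quasi-smooth affinoid space, $\omega$ an $m$-form on $W$, and $c$ a non-zero analytic
function on $W$. For every $M>0$, the function $\abs c$ has a positive lower bound on the set of divisorial
points where $\norm\omega\geq M$.
\end{lemm}

\begin{proof}
Passing to a finite affinoid cover, we may assume that $\Omega_W$ has a basis $\dd y_1,\ldots,\dd y_n$ with
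$\abs{y_i}\leq1$. On the set in question, $J=\norm{\dd y_1\wedge\cdots\wedge\dd y_n}$ has a positive lower
bound. Replacing one $y_i$ by $g$ in \eqref{hadamard} gives $\abs{\partial g/\partial y_i}\leq J^{-1}\abs g$.
Hence $\abs{\partial^\alpha c}\leq J^{-\abs\alpha}\abs c$ for every multi-index $\alpha$. In characteristic
zero the $\partial^\alpha c$ have no common zero, so finitely many of them generate the unit ideal. The lemma
follows.
\end{proof}

\begin{lemm}\label{loja}
Let $z$, $a_1,\ldots,a_\mu$, $b_1,\ldots,b_\nu$ be analytic functions on an affinoid space $V$. Put
$\abs a=\max\abs{a_i}$ and $\abs b=\max\abs{b_j}$. Assume that on $\{z\neq0\}$ the function $\abs a$ is positive
and $\abs b/\abs a$ tends uniformly to $0$ with $\abs z$. Then $\abs b/\abs a\leq C\abs z^\epsilon$ on $\{z\neq0\}$
for some $\epsilon>0$.
\end{lemm}

\begin{proof}
Let $\DD$ be the closed unit disc, and fix $i$. Consider the closed subspace of $V\times\DD^\mu$ with equations
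$a_l=a_iT_l$. Let $V_i$ be the normalization of the union of its irreducible components on which $z$ is not
identically zero. The dense open subset $\{z\neq0\}$ of $V_i$ maps onto $\{z\neq0,\ \abs{a_i}=\abs a\}$. The
functions $b_j/a_i$ are analytic and bounded on it, so they extend to $V_i$ by \ref{general}(1). By continuity
the extensions vanish on $\{z=0\}$. By the Nullstellensatz, a power of each is divisible by $z$.
\end{proof}

\subsection{Charts at the boundary}\label{charts}
Let $(\overline Z,D)$ be a log model of dimension $n$, and let $b\in D\an$ lie on exactly $\rho$ components of
$D$. Then $b$ has an affinoid neighborhood $V\simeq W\times\DD^\rho$ which meets no other component, where $W$
is connected and quasi-smooth and the coordinates $z_1,\ldots,z_\rho$ of $\DD^\rho$ are equations of the
components through $b$. This is Kiehl's tubular neighborhood theorem \cite[Theorem 1.18]{kiehl}; see also
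\cite[Lemma 2.4]{ducros} and its proof. We call $V$ a \emph{chart}, and write
\[V^*=V\setminus D\an,\qquad\ell=-\log\abs{z_1\cdots z_\rho},\qquad
\dlog z=\frac{\dd z_1}{z_1}\wedge\cdots\wedge\frac{\dd z_\rho}{z_\rho}.\]
When a component $E$ of $D$ meeting $V$ is under discussion, we number the coordinates so that $z_1$ is its
equation.

Functions and $m$-forms on $V^*$ have Laurent expansions
\[g=\sum_{\alpha\in\Z^\rho}g_\alpha z^\alpha,\qquad
\omega=\sum_{\alpha\in\Z^\rho}\omega_\alpha z^\alpha(\dlog z)^m,\]
whose coefficients are functions and $m$-forms on $W$. For $w\in W$ and $r\in(0,1]^\rho$, the \emph{Gauss point}
$\gamma(w,r)$ is defined by $\abs{g(\gamma(w,r))}=\max\abs{g_\alpha(w)}r^\alpha$. If $w$ is divisorial with
coordinates $t'$, then $\gamma(w,r)$ is divisorial, and $t'$ together with the rescaled $z_i$ are coordinates
there. Hence
\begin{equation}\label{gaussnorm}
\norm\omega(\gamma(w,r))=\max_\alpha\norm{\omega_\alpha}(w)\,r^\alpha.
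\end{equation}

Now let $x$ be any divisorial point of $V$. Its image $w\in W$ is divisorial; let $t'$ be coordinates at $w$. Put
\[x^\sharp=\gamma\bigl(w,(\abs{z_i(x)})_i\bigr),\qquad
J(x)=\norm{\dd t'_1\wedge\cdots\wedge\dd t'_{n-\rho}\wedge\dlog z}(x)\in(0,1].\]
A Laurent series over $\hr w$ is at most as large at $x$ as at $x^\sharp$. Therefore
\begin{equation}\label{sharp}
\norm\omega(x)\leq J(x)^m\,\norm\omega(x^\sharp).
\end{equation}

\subsection{Meromorphy along a component}\label{along}
Let $g$ be analytic on $(\overline Z\setminus D)\an$, let $E$ be a component of $D$ and let $N$ be an integer.
In a chart meeting $E$, consider the condition
\[g_\alpha=0\quad\text{whenever}\quad\alpha_1<-N.\]
The coefficient of each power of $z_1$ in $g$ is a function on the connected quasi-smooth space
$W\times(\DD\setminus\{0\})^{\rho-1}$. So the condition holds as soon as $z_1^Ng$ extends analytically near one
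point of this space, and it then gives such an extension near all of them. Since $E\an$ is connected, the condition
holds in every chart meeting $E$ if it holds in one. If this happens for some $N$, we say that $g$ is
\emph{meromorphic along} $E$.

If $U\subset\overline Z$ is Zariski-open and $g$ is meromorphic along every component of $D$ meeting $U$, then $g$
is meromorphic on $U\an$. When $U=\overline Z$ it is rational, by \ref{general}(3).

The following statement is a form of the non-archimedean lemma on the logarithmic derivative; compare
\cite{cherry-ru,hsx}.

\begin{prop}\label{pullback}
Let $X$ and $Y$ be varieties and let $f\colon X\an\to Y\an$ be \'etale on a dense Zariski-open subset of $X\an$. If
$\omega$ is a logarithmic $m$-form on $Y$, then $f^*\omega$ is a logarithmic $m$-form on $X$.
\end{prop}

\begin{proof}
Take log models $(\overline X,B)$ and $(\overline Y,D)$. The morphism $\overline Y\setminus D\to Y$ is the blow-up of
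an ideal. The inverse image of this ideal on the smooth space $(\overline X\setminus B)\an$ is non-zero, hence
invertible outside a Zariski-closed subset of codimension at least $2$. Outside that subset $f$ lifts to
$(\overline Y\setminus D)\an$. By \ref{general}(1), $f^*\omega$ is thus an analytic $m$-form on
$(\overline X\setminus B)\an$. Its norm is bounded, by \ref{norm}. By \eqref{gaussnorm}, its Laurent expansion in any
chart has only non-negative exponents. So it is an analytic section of $m(K_{\overline X}+B)$, and it is algebraic by GAGA.
\end{proof}

\section{The proofs}\label{proofs}

We first show that a point $x$ with $J(x)$ close to $1$ is close to $x^\sharp$, in any residue characteristic.

\begin{lemm}\label{near-gauss}
Let $V$ be a chart, let $g\in\OO(V^*)$ and let $r_0\in(0,1]$. There exists $J_0<1$ such that
\[\max(1,\abs{g(x^\sharp)})\leq2\max(1,\abs{g(x)})\]
for every divisorial point $x\in V$ with $J(x)\geq J_0$ and $\abs{z_i(x)}\geq r_0$ for all $i$.
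\end{lemm}

\begin{proof}
Let $x$ be divisorial, with image $w\in W$. We claim that every $P\in\hr w[z]$ of degree at most $\delta$ satisfies
\begin{equation}\label{poly}
\abs{P(x)}\geq J(x)^{2\delta}\abs{P(x^\sharp)}.
\end{equation}
This implies the lemma. Indeed, on $\{\abs{z_i}\geq r_0\}$ the function $g$ differs by at most $1$ from a truncation
$z^{-\beta}P$ of its Laurent series, where $P\in\OO(W)[z]$ has some degree $\delta$. It then suffices to take
$J_0^{2\delta}\geq1/2$.

To prove \eqref{poly}, rescale the $z_i$ so that $\abs{z_i(x)}=1$. Put $F=\hr x$ and $J=J(x)$, and let $\tau$ be as in
\eqref{taylor}. Let $t'$ be coordinates at $w$, and regard $y=(t',z)$ as an element of $(F^\circ)^n$. The series
$\Psi=\tau(y)-y$ has coefficients in $F^\circ$ and no constant term. Its linear part is a matrix $A$ whose determinant
$a$ has absolute value $J$. Hence
\[a^{-1}A^{-1}\Psi(as)=s+(\text{terms of degree}\geq2\text{ with coefficients in }F^\circ).\]
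Over any complete extension $L$ of $F$, the right-hand side is a bijection of the open unit polydisc. So for every
$\lambda\in L^\rho$ with all $\abs{\lambda_i}<J^2$, there is $\sigma\in L^n$ with all $\abs{\sigma_i}<1$ and
$\Psi(\sigma)=(0,\lambda)$.

The embedding $\iota\colon F\to L$ given by $\iota(b)=\tau(b)(\sigma)$ satisfies $\abs{\iota(b)-b}<\abs b$ for $b\neq0$.
It is thus isometric and acts trivially on residue fields. It fixes $t'$, hence the closure of $k(t')$, hence also the
unramified extension $\hr w$ of that closure. It sends $z$ to $z+\lambda$. Therefore $\abs{P(z+\lambda)}=\abs{P(x)}$.

Write $P(z+\Lambda)=\sum p_\alpha\Lambda^\alpha$ with $p_\alpha\in F$. Translation by $z$ preserves the Gauss norm, so
$\max\abs{p_\alpha}=\abs{P(x^\sharp)}$. Take for $\lambda$ the generic point of the polydisc over $F$ of radius
$\theta<J^2$. We get $\abs{P(x)}=\max\abs{p_\alpha}\theta^{\abs\alpha}\geq\theta^\delta\abs{P(x^\sharp)}$, and
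\eqref{poly} follows by letting $\theta$ tend to $J^2$.
\end{proof}

\subsection{Proof of Theorem \ref{polar}}
Let $(\overline Y,D)$ be the given log model of $Y$, and choose a log model $(\overline X,B)$ of $X$. We regard functions
on $X\an$ and $Y\an$ as functions on $(\overline X\setminus B)\an$ and $(\overline Y\setminus D)\an$.

\subsubsection{Notation}
Choose finite families $(h_j)_{j\geq1}$ and $(g_j)_{j\geq1}$ generating the algebras $\OO(X)$ and $\OO(Y)$. We require that
both contain $1$ and that the first contains $h$. Put
\[u=\log\max_j\abs{h_j},\qquad v=\log\max_j\abs{f^*g_j}.\]
These are non-negative functions on $X\an$. Their sublevel sets are compact, for $v$ because $f$ is finite, and they remain
compact in $(\overline X\setminus B)\an$. The $h_j$ and $g_j$ have poles of finite order, so
\begin{equation}\label{moderate}
u(x)\leq C(1+\ell(x))\qquad\text{and}\qquad v(x)\leq C(1+\ell(f(x)))
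\end{equation}
at divisorial points $x$ such that $x$, respectively $f(x)$, lies in a given chart.

Since $Y$ is normal, norms of analytic functions are analytic. Define $c_\beta\in\OO(Y\an)$ by
\[\mathrm N_f\Bigl(T_0+\sum_{j\geq1}T_jh_j\Bigr)=\sum_\beta c_\beta T^\beta,\]
and put $Q_0=\max_{\beta_0=0}\abs{c_\beta}$ and $Q_+=\max_{\beta_0>0}\abs{c_\beta}$. Let $y$ lie in the dense Zariski-open
subset of $Y\an$ over which $f$ is flat, which contains all divisorial points. Let $x_1,\ldots,x_d$ be the preimages of $y$,
counted with their degrees, and put $e_i=e^{u(x_i)}\geq1$. Over an algebraic closure of $\hr y$ the polynomial above is a
product of $d$ factors $T_0+L_i$, where $L_i$ is a linear form of Gauss norm $e_i$. Hence at $y$
\begin{equation}\label{chow}
Q_0=e_1\cdots e_d,\qquad(\min e_i)^{-d}\leq Q_+/Q_0\leq(\min e_i)^{-1}.
\end{equation}
The upper bound comes from expanding the product, and the lower bound from substituting $T_0=-L_i$. By continuity,
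$Q_0\geq1$ on all of $Y\an$, and $Q_+/Q_0\leq e^{-R}$ outside the compact set $f(\{u\leq R\})$.

Call a component of $B$ \emph{good} if all the $f^*g_j$ are meromorphic along it, and a component of $D$ \emph{good} if all
the $c_\beta$ are meromorphic along it. The other components are \emph{bad}. As $\mathrm N_f(h)$ is one of the $c_\beta$, it
suffices to prove that every polar component of $D$ is good.

\subsubsection{Away from the bad components}\label{away}
Let $\mathscr U\subset\overline X\an$ and $\mathscr U'\subset\overline Y\an$ be open neighborhoods of the unions of the bad
components of $B$ and of $D$. We claim that, for divisorial $x$,
\begin{align}
u(x)&\leq C(1+v(x))&&\text{if }x\notin\mathscr U,\label{awayX}\\
v(x)&\leq C(1+u(x))&&\text{if }f(x)\notin\mathscr U'.\label{awayY}
\end{align}
The complements of $\mathscr U$ and $\mathscr U'$ are compact, so we may argue near one of their points. Off the boundary the
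left-hand sides are locally bounded. We are left with a chart meeting only good components; put $z=z_1\cdots z_\rho$.

In such a chart of $\overline X$, the functions $z^Nf^*g_j$ are analytic for large $N$. Moreover
$e^{-v}=\abs{z^N}/\max\abs{z^Nf^*g_j}$ tends uniformly to $0$ with $\abs z$. Lemma \ref{loja} gives $\ell\leq C(1+v)$, and
\eqref{awayX} follows from \eqref{moderate}.

In such a chart of $\overline Y$, the functions $z^Nc_\beta$ are analytic for large $N$, and Lemma \ref{loja} gives
$Q_+/Q_0\leq C\abs z^\epsilon$. With \eqref{chow} this yields $\ell(f(x))\leq C(1+u(x))$, and \eqref{awayY} follows from
\eqref{moderate}.

\subsubsection{Growth at Gauss points}
Let $V$ be any chart of $\overline X$. We claim that
\begin{equation}\label{convex}
u(x)\leq C(1+v(x^\sharp))\qquad\text{for all divisorial }x\in V.
\end{equation}
Let $C_0$ be the maximum of $v$ on the compact set $\{\ell=0\}$. Since $\{v\leq C_0+1\}$ is compact, there is $R>0$ such that
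$v\geq C_0+1$ wherever $\ell\geq R$ on $V^*$. For fixed $w\in W$, the function
\[\phi(s)=v\bigl(\gamma(w,(e^{-s_1},\ldots,e^{-s_\rho}))\bigr)\]
is a supremum of affine functions of $s\in\R_+^\rho$, so it is convex. Put $\abs s=\sum s_i$. If $\abs s\geq R$, then
\[\phi(s)\geq\phi(0)+\frac{\abs s}R\Bigl(\phi\bigl(Rs/\abs s\bigr)-\phi(0)\Bigr)\geq\frac{\abs s}R.\]
Thus $\ell(x)=\ell(x^\sharp)\leq R(1+v(x^\sharp))$, and \eqref{convex} follows from \eqref{moderate}.

\subsubsection{The level of a component}\label{level}
Suppose that some polar component of $D$ is bad, and choose a logarithmic $m$-form $\omega$ with a pole of order $m$ along it.
The morphism $f$ is generically \'etale, so $f^*\omega$ is a logarithmic $m$-form on $X$ by Proposition \ref{pullback}. As
$\abs{d!}=1$, property \ref{norm}(2) gives
\begin{equation}\label{invariance}
\norm{f^*\omega}(x)=\norm\omega(f(x))\qquad\text{for all divisorial }x.
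\end{equation}

Fix finite families of charts whose interiors cover $B\an$ and $D\an$. Let $E$ be a component of $B$ or of $D$, and let $\eta$
be $f^*\omega$ or $\omega$ accordingly. Define the \emph{level} of $E$ as
\[M(E)=\sup\norm{\eta_\alpha}(w),\]
the supremum being taken over the chosen charts meeting $E$, the divisorial points $w\in W$, and the exponents $\alpha$ with
$\alpha_1=0$. It is at most $H=\sup\norm\eta<\infty$, and it is positive if $\eta$ has a pole of order $m$ along $E$. Write
$\gamma_w(r)=\gamma(w,(r,1,\ldots,1))$ for $r\in(0,1]$. Formula \eqref{gaussnorm} has two consequences.
\begin{enumerate}
\item If $M<M(E)$, there are a chosen chart and a divisorial point $w$ such that $\norm\eta(\gamma_w(r))>M$ for all $r\in(0,1]$.
\item If $M\geq M(E)$ and $M>0$, then $E\an$ has an open neighborhood in which every divisorial point $x$ satisfies
$\norm\eta(x^\sharp)\leq M$ in some chosen chart containing $x$. Indeed,
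$\norm\eta(x^\sharp)\leq\max(M(E),H\abs{z_1(x)})$ in every chosen chart meeting $E$.
\end{enumerate}

From now on, let $M$ be the largest level of a bad component of $D$. By the choice of $\omega$ we have $M>0$. By (2) and
\eqref{sharp}, the union of the bad components of $D$ has an open neighborhood $\mathscr U'$ on which $\norm\omega\leq M$.

\subsubsection{The bad components of $B$ have level at most $M$}
Let $E$ be a component of $B$ with $M(E)>M$, and choose $w$ as in \ref{level}(1). By \eqref{invariance}, no point $f(\gamma_w(r))$
lies in $\mathscr U'$. By \eqref{awayY} and \eqref{moderate} there is thus an integer $N$ with
$\abs{f^*g_j(\gamma_w(r))}\leq Cr^{-N}$ for all $r$ and $j$. The Laurent coefficients of $f^*g_j$ with $\alpha_1<-N$ therefore vanish
at $w$. As $w$ is divisorial, they vanish identically. So $E$ is good.

By \ref{level}(2), the union of the bad components of $B$ consequently has an open neighborhood $\mathscr U$ with the following
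property: every divisorial point $x\in\mathscr U$ lies in a chosen chart in which
\begin{equation}\label{ceiling}
\norm{f^*\omega}(x^\sharp)\leq M.
\end{equation}

\subsubsection{Conclusion}
Let $E$ be a bad component of $D$ of level $M$. There are only finitely many chosen charts. So \ref{level}(1) provides one chart
$W\times\DD^\rho$ meeting $E$, divisorial points $w_i\in W$, and numbers $M_i\geq M/2$ tending to $M$, such that the points
$y_i(r)=\gamma_{w_i}(r)$ satisfy
\[\norm\omega(y_i(r))\geq M_i\qquad\text{for all }r\in(0,1].\]
We claim that there is a constant $C$, \emph{independent of $r$}, such that for every $r$, every $i$ large enough in terms of $r$,
and every preimage $x$ of $y_i(r)$,
\begin{equation}\label{goal}
u(x)\leq C\bigl(1+\log(1/r)\bigr).
\end{equation}

By \eqref{moderate} we have $v(x)\leq C(1+\log(1/r))$. If $x\notin\mathscr U$, then \eqref{goal} follows from \eqref{awayX}. If
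$x\in\mathscr U$, work in a chart where \eqref{ceiling} holds. By \eqref{invariance} and \eqref{sharp},
\[M_i\leq\norm{f^*\omega}(x)\leq J(x)^mM.\]
For fixed $r$, the bound on $v(x)$ keeps $x$ in a compact subset of $(\overline X\setminus B)\an$. Hence the coordinates $z_l$ of the
chart satisfy $\abs{z_l(x)}\geq r_0$, with $r_0>0$ independent of $i$. Apply Lemma \ref{near-gauss} to the finitely many chosen charts
of $\overline X$ and functions $f^*g_j$. Since $M_i/M\to1$, we get $v(x^\sharp)\leq v(x)+\log2$ for all large $i$. Now \eqref{goal}
follows from \eqref{convex}.

By \eqref{goal} and \eqref{chow}, there are $C$ and $N$, independent of $r$, with $\abs{c_\beta(y_i(r))}\leq Cr^{-N}$ for all $\beta$ and
all $i$ large enough in terms of $r$. Let $c$ be a non-zero Laurent coefficient of some $c_\beta$, with exponent $\alpha$. Then
\[\Bigl(\inf_i\abs{c(w_i)}\Bigr)\,r^{\alpha_1}\leq Cr^{-N}\qquad\text{for all }r\in(0,1].\]
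The infimum is positive, by Lemma \ref{izumi} applied to the affinoid space $\{\ell=0\}$ and the points $y_i(1)$. Letting $r$ tend to zero
gives $\alpha_1\geq-N$. So all the $c_\beta$ are meromorphic along $E$, which contradicts the badness of $E$. \qed

\subsection{Proof of Proposition \ref{suffice}}\label{proof-suffice}
We use the following result of Birkar, Cascini, Hacon and McKernan \cite[Theorem 1.2 and Corollary 3.9.2]{bchm}. By the Lefschetz principle
it holds over any algebraically closed field of characteristic zero. Let $(Z,\Delta)$ be a projective Kawamata log terminal pair, where
$\Delta$ is a big $\Q$-divisor and $K_Z+\Delta$ is pseudo-effective. Then there is a birational map $\psi\colon Z\dashrightarrow Z'$ to a normal
projective variety such that $\psi^{-1}$ contracts no divisor, $K_{Z'}+\psi_*\Delta$ is semi-ample, and $\psi$ identifies the sections of
$m(K_Z+\Delta)$ and $m(K_{Z'}+\psi_*\Delta)$ for sufficiently divisible $m$.

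We may assume $\dim Y>0$. Embed $Y$ as a closed subvariety of $\A^N$. Let $\overline Y$ be a projective resolution of its closure in $\PP^N$ such
that the pull-back $A$ of the hyperplane at infinity has simple normal crossing support $D$. Then $(\overline Y,D)$ is a log model, and $A$ is big
and base point free. Let $G$ be a general member of $\abs A$, and put
\[\Delta=D-\epsilon A+\epsilon G\]
with $\epsilon>0$ small and rational. The divisor $\Delta$ has simple normal crossing support and coefficients in $[0,1)$, so $(\overline Y,\Delta)$
is Kawamata log terminal. It is big, and it is $\Q$-linearly equivalent to $D$. As $\kappa(Y)\geq0$, the result above applies and gives
$\psi\colon\overline Y\dashrightarrow Y'$.

Since $\psi^{-1}$ contracts no divisor, $\psi$ identifies an open subset $U$ of $\overline Y$ with an open subset of $Y'$ whose complement has
codimension at least $2$. For sufficiently divisible $m$, the system $\abs{m(K_{\overline Y}+D)}$ has no base point on $U$. Every component of $D$
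meeting $U$ is therefore polar.

Let $g\in\OO(Y\an)$ be meromorphic along the polar components. By \ref{along} it is meromorphic on $U\an$. By \ref{general}(2) it extends
meromorphically to $(Y')\an$. It is thus rational by \ref{general}(3), and regular on $Y$ by \ref{general}(4). \qed

\subsection{Proof of Theorem \ref{main}}
It suffices to treat case (2). Since $Y$ is affine, we have to show that $f^*g\in\OO(X)$ for every $g\in\OO(Y)$. By Lemma \ref{descent} we may assume
that $k$ is algebraically closed and $\abs{k^\times}=\R_+^\times$. By \ref{general}(4) it is enough to show that $f^*g$ is rational. Normalization
commutes with analytification, and $f$ lifts to a finite surjective morphism of the same degree between the normalizations. So we may assume that $X$
and $Y$ are normal.

By Theorem \ref{polar} and Proposition \ref{suffice}, we have $\mathrm N_f(h)\in\OO(Y)$ for every $h\in\OO(X)$. Apply this to $\lambda-h$ for $d+1$
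values of $\lambda\in k$. It follows that the characteristic polynomial of $h$ has its coefficients in $\OO(Y)$. Hence, inside the integral domain
$\OO(X\an)$, the algebra generated by $\OO(X)$ and $f^*\OO(Y)$ is integral over $f^*\OO(Y)$. Its transcendence degree is therefore $\dim Y=\dim X$, so
$f^*g$ is algebraic over $k(X)$.

Choose a non-zero $a\in\OO(X)$ such that $a\,f^*g$ is integral over $\OO(X)$. In every chart of a log model of $X$, this function is bounded by
$C\abs{z_1\cdots z_\rho}^{-N}$ for some $N$. It is thus meromorphic along all boundary components, hence rational by \ref{along}. So $f^*g$ is rational. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $f\colon X\an\to Y\an$ be an isomorphism. Proposition \ref{pullback}, applied after a field extension, shows that $\kappa(X)\geq0$. By Theorem
\ref{main}, both $f$ and $f^{-1}$ are algebraic. \qed

\subsection{Proof of Theorem \ref{exotic}}
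Let $E$ be the base change to $k$ of an elliptic curve over $\Q$ with good reduction at $p$. Put $E^*=E\setminus\{0\}$ and $S=E^*\times E^*$. We construct
bundles $\mathscr F_{a,b}$ on $S$, for $a,b\in E(k)$, which are trivial for $a=0$ and satisfy $\mathscr F_{a,pb}\simeq\mathscr F_{pa,b}$. We then compose
infinitely many of these isomorphisms.

\subsubsection{A family of bundles}
Let $\mathscr P$ be the restriction of the Poincar\'e bundle to $E^*\times E$. It is trivial on $E^*\times\{0\}$ and satisfies
$(1\times[p])^*\mathscr P\simeq\mathscr P^{\otimes p}$. It is associated with the difference of the diagonal and $E^*\times\{0\}$. These two curves are
disjoint and have trivial normal bundles. Hence $\xi=[\mathscr P]-1$ is the difference of the classes of their structure sheaves, and $\xi^2=0$ in
$K_0(E^*\times E)$. In particular $[\mathscr P^{\otimes j}]=1+j\xi$ for all $j\in\Z$.

On $S\times E\times E$, with points $(c_1,c_2,a,b)$, let $\mathscr P_1$ and $\mathscr P_2$ be the pull-backs of $\mathscr P$ by $(c_1,a)$ and $(c_2,b)$.
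Let $\xi_1$ and $\xi_2$ be the corresponding classes. For $r\geq3$ put
\[\mathscr F=(\mathscr P_1\otimes\mathscr P_2)\oplus\mathscr P_1^{-1}\oplus\mathscr P_2^{-1}\oplus\OO^{r-3},
\qquad\text{so that}\qquad[\mathscr F]=r+\xi_1\xi_2.\]
This class equals $r$ on $\{a=0\}$. Its pull-backs by $(a,b)\mapsto(a,pb)$ and $(a,b)\mapsto(pa,b)$ are both equal to $r+p\,\xi_1\xi_2$.

Let $\Lambda\subset E(k)$ be the kernel of reduction. Let $T\subset E$ be the complement of one point outside $\Lambda$, and put $T'=T\cap[p]^{-1}(T)$. The curves
$T$ and $T'$ are affine. No point of $E\setminus T'$ reduces to zero, so $\Lambda$ lies in a compact subset of $(T')\an$.

On an affine scheme, bundles with the same class in $K_0$ are stably isomorphic. For $r$ large there are thus a trivialization $\iota$ of $\mathscr F$ on
$S\times\{0\}\times T$, and an algebraic family of isomorphisms
\[\varphi_{a,b}\colon\mathscr F_{a,pb}\xrightarrow{\ \sim\ }\mathscr F_{pa,b},\qquad(a,b)\in T'\times T'.\]

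We can arrange that $\varphi_{0,b}$ is the identity in the trivialization $\iota$. Indeed, let $G\in\mathrm{GL}_r(\OO(S\times T'))$ be its matrix. Replace
$\mathscr F$ by $\mathscr F\oplus\OO^r$ and $\varphi$ by $\varphi\oplus G^{-1}$. The matrix becomes $\operatorname{diag}(G,G^{-1})$, which by Whitehead's lemma is a
product of block unitriangular matrices. Since $S\times T'\times T'$ is affine, the off-diagonal blocks extend from $\{a=0\}$ to homomorphisms between the two summands
of the target of $\varphi$. So the product extends to an automorphism of the target, and we compose $\varphi$ with its inverse. We still write $r$ for the rank.

\subsubsection{Analytic triviality}
Let $a,b\in\Lambda$. We show that $\mathscr F_{a,b}\an$ is trivial. Put $a_j=p^ja$, so that $a_j\to0$. Multiplication by $p$ is surjective on $\Lambda$, because $k$
is algebraically closed and the formal group of $E$ has finite height. Choose $b_j\in\Lambda$ with $b_0=b$ and $pb_{j+1}=b_j$. Put $\mathscr F_j=\mathscr F_{a_j,b_j}$.
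Then $\varphi_j=\varphi_{a_j,b_{j+1}}$ is an isomorphism from $\mathscr F_j$ to $\mathscr F_{j+1}$.

Extend $\iota$ and $\iota^{-1}$ to homomorphisms $\alpha\colon\mathscr F\to\OO^r$ and $\beta\colon\OO^r\to\mathscr F$ on $S\times T\times T$. Let $\alpha_j$ and $\beta_j$
be their values at $(a_j,b_j)$. The matrices
\[\alpha_j\beta_j\qquad\text{and}\qquad\alpha_{j+1}\varphi_j\beta_j\]
are the values at $(a_j,b_j)$ and $(a_j,b_{j+1})$ of two fixed matrices of regular functions on $S\times T'\times T'$, both equal to the identity on $\{a=0\}$. As
$a_j\to0$ and the $b_j$ stay in a compact set, they tend to the identity uniformly on every affinoid domain $S_0$ of $S\an$.

For large $j$, the map $\alpha_j$ is therefore surjective on $S_0$. It is then an isomorphism, with inverse $\beta_j(\alpha_j\beta_j)^{-1}$. Put
$\Phi_j=\alpha_j\varphi_{j-1}\cdots\varphi_0\colon\mathscr F_0\to\OO^r$. On $S_0$ the $\Phi_j$ are isomorphisms for large $j$, and
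\[\Phi_{j+1}\Phi_j^{-1}=(\alpha_{j+1}\varphi_j\beta_j)(\alpha_j\beta_j)^{-1}\longrightarrow1.\]
By the ultrametric inequality, $\Phi_j$ converges on $S_0$ to an isomorphism. The $\Phi_j$ do not depend on $S_0$, so the limits glue to a trivialization of
$\mathscr F_{a,b}\an$.

\subsubsection{Algebraic non-triviality}
Let $A$ be the square of our elliptic curve over $\overline\Q$. As $\Lambda$ is uncountable, we can choose $a,b\in\Lambda$ so that $(a,b)$ lies over the generic point
of $A$. Put $\mathscr E=\mathscr F_{a,b}$. By the Whitney formula, $c_2(\mathscr E)=-[(a,b)]$ in $\mathrm{CH}_0(S)$.

This class is non-zero, by Mumford's theorem \cite{mumford} in the form given by Bloch and Srinivas \cite[proof of Proposition 1]{bs}. Indeed, if it vanished, a non-zero
multiple of the diagonal of $A\times A$ would be rationally equivalent to a cycle supported on $(Z_1\times A)\cup(A\times Z_2)$, where $Z_1$ and $Z_2$ are curves. Such a
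cycle acts as zero on $H^0(A,\Omega^2)$, and this space is non-zero.

Let $X$ be the total space of $\mathscr E$. Along the zero section its tangent bundle is $\OO^2\oplus\mathscr E$, which has non-zero second Chern class. The tangent bundle
of $S\times\A^r$ is trivial. Hence $X$ is not isomorphic to $S\times\A^r$, although $X\an\simeq(S\times\A^r)\an$. \qed

\begin{thebibliography}{BCHM10}

\bibitem[BOSY25]{bosy} B.~Bakker, A.~Oswal, A.~N.~Shankar and Z.~Yao,
\emph{$p$-adic hyperbolicity for Shimura varieties and period images}, arXiv:2509.25461.

\bibitem[Ber90]{berkovich1990} V.~G.~Berkovich,
\emph{Spectral theory and analytic geometry over non-Archimedean fields},
Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Ber93]{berkovich1993} V.~G.~Berkovich,
\emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[BCHM10]{bchm} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan,
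\emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BS83]{bs} S.~Bloch and V.~Srinivas,
\emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).

\bibitem[BGR84]{bgr} S.~Bosch, U.~G\"untzer and R.~Remmert,
\emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. 261, Springer, 1984.

\bibitem[Che02]{cherry} W.~Cherry,
\emph{Non-Archimedean big Picard theorems}, arXiv:math/0207081.

\bibitem[CR04]{cherry-ru} W.~Cherry and M.~Ru,
\emph{Rigid analytic Picard theorems}, Amer. J. Math. \textbf{126} (2004).

\bibitem[Duc18]{families} A.~Ducros,
\emph{Families of Berkovich spaces}, Ast\'erisque \textbf{400} (2018).

\bibitem[Duc24]{ducros} A.~Ducros,
\emph{Automatic meromorphy in non-archimedean geometry}, arXiv:2407.20915.

\bibitem[EL00]{esnault-levine} H.~Esnault and M.~Levine,
\emph{The Steinberg curve}, Amer. J. Math. \textbf{122} (2000).

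\bibitem[Har70]{hartshorne} R.~Hartshorne,
\emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[HSX20]{hsx} D.~T.~Huynh, R.~Sun and S.-Y.~Xie,
\emph{Big Picard theorem for jet differentials and non-archimedean Ax--Lindemann theorem}, arXiv:2012.12656.

\bibitem[Kie67]{kiehl} R.~Kiehl,
\emph{Die de Rham Kohomologie algebraischer Mannigfaltigkeiten \"uber einem bewerteten K\"orper},
Publ. Math. IH\'ES \textbf{33} (1967).

\bibitem[KO75]{ko} S.~Kobayashi and T.~Ochiai,
\emph{Meromorphic mappings onto compact complex spaces of general type}, Invent. Math. \textbf{31} (1975).

\bibitem[KS06]{ks} M.~Kontsevich and Y.~Soibelman,
\emph{Affine structures and non-Archimedean analytic spaces},
in The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006.

\bibitem[Mum69]{mumford} D.~Mumford,
\emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1969).

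\bibitem[MN15]{mn} M.~Musta\c{t}\u{a} and J.~Nicaise,
\emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton},
Algebr. Geom. \textbf{2} (2015).

\bibitem[OSZ23]{osz} A.~Oswal, A.~N.~Shankar and X.~Zhu, with A.~Patel,
\emph{$p$-adic hyperbolicity for moduli spaces of abelian motives}, arXiv:2310.06104.

\bibitem[Sak77]{sakai} F.~Sakai,
\emph{Kodaira dimensions of complements of divisors},
in Complex analysis and algebraic geometry, Iwanami Shoten, 1977.

\bibitem[Tem16]{temkin} M.~Temkin,
\emph{Metrization of differential pluriforms on Berkovich analytic spaces},
in Nonarchimedean and tropical geometry, Simons Symposia, Springer, 2016.

\end{thebibliography}

\end{document}
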